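\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\head}[1]{\par\medskip\noindent #1.\ }
\newcommand{\cell}{\operatorname{cell}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\T}{\mathcal T}
\title{THE FINITE BASIS PROBLEM FOR FINITE SEMIGROUPS IS UNDECIDABLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}ABSTRACT\end{center}
\begin{quote}
No algorithm decides whether the identities of a finite semigroup have a finite basis. The problem is $\Sigma^0_2$-complete, already for six-generated nilpotent semigroups with an identity element adjoined.
\end{quote}

A \emph{value} of a word $u$ is its image $\theta(u)$ under a substitution $\theta$ of nonempty words for letters. The word $u$ is \emph{avoidable} if, over some finite alphabet, infinitely many words have no value of $u$ as a factor. Values also govern the deduction of semigroup identities. An identity $u\approx v$ \emph{follows} from a set of identities if one can pass from $u$ to $v$ by steps $p\theta(s)q\mapsto p\theta(t)q$, where $s\approx t$ or $t\approx s$ belongs to the set. A semigroup is \emph{finitely based} if all its identities follow from finitely many of them. Tarski asked whether finitely based finite algebras can be recognized by an algorithm. For arbitrary algebras McKenzie [1] answered in the negative. For semigroups the question is a central problem of the subject (see the survey [2]), and I know of no earlier solution.

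The main algorithmic result on this question came from avoidable words. These words were characterized in [3] and [4]. By [4], a word is unavoidable exactly when it has a value that is a factor of one of the Zimin words $Z_1=\xi_1$, $Z_{k+1}=Z_k\xi_{k+1}Z_k$. The alphabet needed for avoidance was estimated in [5] and by Melnichuk [6]. She avoids all avoidable words in $k$ letters at once over $2k+4$ letters, which gives an infinite finitely generated semigroup in which all these words are identically zero. In [7] and [8] Ochem showed that the least alphabet for a single word can be arbitrarily large, and that avoidability over two letters is undecidable.

M.~Sapir used infinite semigroups of this kind to attack Tarski's problem. A finite semigroup is \emph{inherently nonfinitely based} if no finite set of its identities defines a locally finite variety. In [9] this is shown to happen exactly when the semigroup satisfies no nontrivial identity $Z_k\approx w$, and in [10] the property is shown to be decidable. This leaves the semigroups whose identities have no finite basis for other reasons. Perkins [11] found one among the \emph{nilpotent monoids}, that is, nilpotent semigroups with an identity element adjoined. Jackson and O.~Sapir [12] found infinite chains of such monoids in which finitely based and nonfinitely based members alternate.

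The aim of this paper is to settle the problem.

\head{THEOREM} \emph{The set of multiplication tables of finitely based finite semigroups is $\Sigma^0_2$-complete. In particular, it is undecidable. Both statements remain true for nilpotent monoids with six generators.}

\head{PROOF} Membership in $\Sigma^0_2$ rests on Sapir's algorithm. We claim that a finite semigroup $S$ is finitely based if and only if it is not inherently nonfinitely based and, for some $k$,
\begin{quote}
$(*)$ every finite semigroup that satisfies the identities of $S$ in at most $k$ letters satisfies all identities of $S$.
\end{quote}
Necessity is clear, since $S$ generates a locally finite variety. Conversely, take a finite set of identities of $S$ that defines a locally finite variety. Add a finite basis for the identities of $S$ in at most $k$ letters, which exists by Birkhoff's theorem [13]. The resulting variety is generated by its finite members, so by $(*)$ it satisfies all identities of $S$. This proves the claim.

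One can decide whether a finite semigroup $S'$ satisfies the $k$-letter identities of $S$, by computing the free semigroup of rank $k$ in the variety generated by $S\times S'$. The case $k=|S'|$ decides whether $S'$ satisfies all identities of $S$. Thus $(*)$ is a $\Pi^0_1$ condition on $(S,k)$, and by [10] the finite basis property is $\Sigma^0_2$.

The rest of the paper proves hardness. We construct a finite monoid whose identities exchange certain occurrences of letters, subject to conditions that involve at most six letters at a time. Usually the exchanges can be made one by one. The only exception is a closed circuit of conditions, which forces a factor $c_N\cdots c_1\,d_1\cdots d_N$ to become $d_1\cdots d_N\,c_N\cdots c_1$ in a single step. In that step every $c_i$ passes every $d_j$, and the conditions on these $N^2$ passings check a run of a machine. The use of limited words and the treatment of frequent letters in Lemma 5 follow [12]. The method of Lemma 4, exhibiting identities that cannot be derived with few letters, goes back to [11].

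Fix an integer $n\ge12$. A word is \emph{limited} if no letter occurs in it more than $n$ times. We write $x[k]$ for the $k$th occurrence of a letter $x$. We write $u|_E$ for the word obtained from $u$ by erasing all letters outside a set $E$.

\head{DEFINITION 1} A nonempty word $X$ is a \emph{block} of a limited word $u$ if
\[
u=u_0Xu_1X\cdots Xu_n,\qquad\text{where $u_9$ is empty.}
\]
Since $u$ is limited, the letters of $X$ are distinct and occur in no $u_i$. The $k$th displayed \emph{copy} of $X$, denoted $X[k]$, consists of the $k$th occurrences of these letters.

If $x$ is a letter of $X$, the other letters of $X$ are exactly those that occur between $x[9]$ and $x[10]$. The letters stand in $X$ in the order of their first occurrences. Hence distinct blocks have no common letter. For each $k$ the blocks are linearly ordered by the rule: $X<_kY$ if $X[k]$ precedes $Y[k]$.

\head{DEFINITION 2} Two blocks form a \emph{link} $X\to Y$ if the copies
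\[
X[7],\ Y[5],\ X[8],\ Y[6]
\]
stand in this order with nothing between them. Then $Y$ is the \emph{successor} of $X$, $X$ is the \emph{predecessor} of $Y$, and the two are \emph{neighbours}. A block has at most one successor and at most one predecessor. Links form no cycles, because $X\to Y$ implies $X<_5Y$.

A block $X$ is \emph{proper} if both of the following hold:
\begin{itemize}
\item $X[5]$ and $X[6]$ are adjacent, or $X$ has a predecessor;
\item $X[7]$ and $X[8]$ are adjacent, or $X$ has a successor.
\end{itemize}

\head{DEFINITION 3} Consider any set with linear orders $<_{11},\dots,<_n$, for example the set of blocks of a word. A pair $(x,y)$ of distinct elements has one of four \emph{kinds}, according to the truth values of $x<_{11}y$ and $x<_{12}y$. We name these kinds \emph{initial}, \emph{odd}, \emph{even} and \emph{terminal}. The kind of a link $X\to Y$ is that of $(X,Y)$. The \emph{type} of a sextuple of elements, not necessarily distinct, records which of the relations $<_{11},\dots,<_n$ hold between its entries. There are finitely many types. Fix a set $\T$ of types.

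A \emph{model of size $N\ge2$} consists of distinct symbols $c_1,d_1,\dots,c_N,d_N$ and linear orders $<_{11},\dots,<_n$ on them with the following properties:
\begin{itemize}
\item $(c_1,d_1)$ is initial, $(c_N,d_N)$ is terminal, the other pairs $(c_i,d_i)$ are odd, and the pairs $(d_i,c_{i+1})$ are even;
\item for $1\le i,j<N$, the type of $(d_j,c_{j+1},d_{j+1},c_i,d_i,c_{i+1})$ belongs to $\T$.
\end{itemize}

The theorem will be deduced from the following statement.

\head{PROPOSITION} \emph{From $n$ and $\T$ one can compute a finite nilpotent monoid $S$ with six generators that is finitely based if and only if the sizes of the models are bounded.}

\head{PROOF} We first describe the identities that $S$ is to satisfy.

\head{DEFINITION 4} Let $u$ be limited. For distinct blocks $X,Y$, the \emph{cell} $\cell(X,Y)$ is the ordered pair of copies $(X[1],Y[2])$. For a link $X\to Y$, the \emph{switch} $\sw(X,Y)$ is the ordered pair $(X[4],Y[3])$. Cells and switches are called \emph{bits}. The \emph{state} of a bit is $0$ if its two copies stand in $u$ in the listed order, and $1$ otherwise.

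We draw the following \emph{arrows} between bits:
\begin{itemize}
\item $\cell(X,Y)\Rightarrow\sw(X,Y)$, if $X\to Y$ is an initial link;
\item $\sw(X,Y)\Rightarrow\sw(Y,Z)$, if $X\to Y$ is initial or odd, $Y\to Z$ is even, and $Z<_1X$;
\item $\sw(X,Y)\Rightarrow\sw(Y,Z)$, if $X\to Y$ is even, $Y\to Z$ is odd or terminal, and $X<_2Z$;
\item $\sw(X,Y)\Rightarrow\cell(X,Y)$, if $X\to Y$ is a terminal link.
\end{itemize}
At most one arrow leaves any bit. An arrow is \emph{violated} if it leads from a bit in state $1$ to a bit in state $0$.

\head{DEFINITION 5} A switch is \emph{free} if both its blocks are proper. The cell $\cell(X,Y)$ is \emph{free} if $X$ and $Y$ are proper and the following conditions hold:
\begin{itemize}
\item[(F1)] if $B\to Y\to B'$, then $X$ is not strictly between $B$ and $B'$ in the order $<_1$;
\item[(F2)] if $A\to X\to A'$, then $Y$ is not strictly between $A$ and $A'$ in the order $<_2$;
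\item[(F3)] if $A\to X\to A'$ and $B\to Y\to B'$, then the type of $(A,X,A',B,Y,B')$ belongs to $\T$.
\end{itemize}

\head{DEFINITION 6} Let $u$ be limited and let $v$ be a rearrangement of $u$. We identify the occurrence $x[k]$ in $u$ with $x[k]$ in $v$. We write $u\sim v$ if
\begin{itemize}
\item[(E1)] $u$ and $v$ have the same blocks;
\item[(E2)] any two occurrences that stand in opposite orders in $u$ and $v$ lie, one in each, in the two copies of a free bit of $u$;
\item[(E3)] the same arrows are violated in $u$ and in $v$.
\end{itemize}

\head{REMARK} Assume (E2). Call an occurrence \emph{fixed} if it keeps its order relative to every other occurrence. Two fixed occurrences are adjacent in $u$ if and only if they are adjacent in $v$. This has two consequences.

First, (E1) holds as soon as every block of $u$ with a nonfixed occurrence is a block of $v$. Indeed, the remaining blocks of $u$ are blocks of $v$ as well. Any further block of $v$ would have no letter in common with these. All its occurrences would therefore be fixed, and it would be a block of $u$.

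Second, occurrences with numbers at least $5$ are fixed, and occurrences with equal numbers keep their order. So under (E1) and (E2) the two words have the same links, proper blocks and orders $<_k$. Hence they have the same bits, free bits and arrows. Thus (E3) is meaningful, and $\sim$ is an equivalence relation.

\head{LEMMA 1} \emph{Let $u$ and $U=p\theta(u)q$ be limited, where the substitution $\theta$ may erase letters. Say that a block $X$ of $u$ survives if $\theta(X)$ is nonempty.}

\emph{a) If $X$ survives, then $\theta(X)$ is a block of $U$ whose $k$th copy is the image of $X[k]$. Distinct surviving blocks have distinct images. Links and the orders $<_k$ pass from surviving blocks to their images.}

\emph{b) If $X$ is proper and survives, then $\theta(X)$ is proper. It has a successor (predecessor) exactly when $X$ has a surviving one, and this neighbour is the image of that of $X$.}

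\emph{c) If $u\sim v$, then $U\sim V$, where $V=p\theta(v)q$. Every bit with different states in $U$ and $V$ is the image of a bit of $u$.}

\head{PROOF} a) The images of $X[1],\dots,X[n]$ are $n$ disjoint copies of $\theta(X)$, the ninth adjacent to the tenth. Since $U$ is limited, their letters occur nowhere else. The assertions follow.

b) If $X[7]$ and $X[8]$ are adjacent, or if the successor of $X$ does not survive, then the seventh and eighth copies of $\theta(X)$ are adjacent. Otherwise the link from $X$ to its successor passes to $U$. Predecessors are treated in the same way.

c) The identification of occurrences in $u$ and $v$ induces a bijection between the positions of $U$ and $V$. It reverses the order of two positions only if they lie in the images of the two copies of a free bit. Such positions carry different letters, so this bijection is the identification of Definition 6.

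By a) and b), the image of a free bit whose two blocks survive is a free bit of $U$. This gives (E2) and the last assertion. The images of surviving blocks are blocks of both $U$ and $V$, so the Remark gives (E1).

For (E3), it suffices to consider an arrow of $U$ with an end that changes state. This end is the image of a free bit. The arrow involves only the two blocks of that end and at most one of their neighbours. By a) and b) it is the image of an arrow of $u$, with the same states. So (E3) for $u,v$ applies. Lemma 1 is proved.

\head{LEMMA 2} \emph{Let $u,v$ be limited. If $u|_E\sim v|_E$ for every set $E$ of at most six letters, then $u\sim v$.}

\head{PROOF} One-letter sets show that $v$ is a rearrangement of $u$. By Lemma 1a), if $X$ is a block of a limited word $w$ and $X|_E$ is nonempty, then $X|_E$ is a block of $w|_E$. We need a converse.
\begin{quote}
$(**)$ If a letter $x$ belongs to a block of $w|_E$ for every $E\ni x$ with $|E|\le4$, then $x$ belongs to a block of $w$.
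\end{quote}
To prove this, note that $x$ occurs $n$ times. Let $H$ consist of $x$ and the letters occurring between $x[9]$ and $x[10]$. For $E$ as in $(**)$, the block of $x$ in $w|_E$ has the set of letters $H\cap E$. Taking $E=\{x,y,z\}$, we see that $w|_{\{y,z\}}$ is $(yz)^n$ or $(zy)^n$ for all distinct $y,z\in H$. Hence $w|_H=X^n$, where $X$ lists $H$ in the order of first occurrences.

Taking $E=\{x,y,z,t\}$ with $t\notin H$, we see that $t$ does not occur between $y[k]$ and $z[k]$ for any $k$. Thus the $n$ copies of $X$ are factors of $w$. The ninth and tenth are adjacent by the choice of $H$. This proves $(**)$.

\smallskip
\emph{Condition (E1).} Let $X$ be a block of $u$, and let $x$ be one of its letters. By the hypothesis and $(**)$, $x$ belongs to a block $X'$ of $v$. For every $E\ni x$ with $|E|\le3$, the words $u|_E$ and $v|_E$ have the same blocks, so $X|_E=X'|_E$. Hence $X=X'$. The roles of $u$ and $v$ may be exchanged.

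\smallskip
\emph{Condition (E2).} Suppose that $x[i]$ and $y[j]$ change order. For every $E\supseteq\{x,y\}$ with $|E|\le6$, they lie in the two copies of a free bit of $u|_E$. We may thus assume that $(i,j)$ is $(1,2)$ or $(4,3)$. Adding $x,y$ to the sets in $(**)$ and then erasing the added letters, we find that $x$ and $y$ belong to blocks $X$ and $Y$ of $u$. For each $E$ as above, $X|_E$ and $Y|_E$ are distinct proper blocks of $u|_E$.

We show that $X$ is proper. Suppose that a letter $z$ occurs between $X[7]$ and $X[8]$. Whenever $E\supseteq\{x,y,z\}$ and $|E|\le6$, the proper block $X|_E$ must have a successor, and this successor contains $z$. A set of at most four letters containing $z$ has at most six letters after $x,y$ are added. So $(**)$ shows that $z$ belongs to a block $Z$ of $u$, and $X|_E\to Z|_E$ for all these $E$.

It follows that $X[7],Z[5],X[8],Z[6]$ stand in this order in $u$. Any letter $t$ between two consecutive ones would contradict the link for $E=\{x,y,z,t\}$. Thus $X\to Z$. The same argument applies between $X[5]$ and $X[6]$, and to $Y$. So $X$ and $Y$ are proper.

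If $(i,j)=(4,3)$, then $X|_E\to Y|_E$. By Lemma 1b) we have $X\to Y$, and $\sw(X,Y)$ is free. If $(i,j)=(1,2)$, let $E$ consist of $x$, $y$ and one letter from each neighbour of $X$ or $Y$. Then $|E|\le6$. By Lemma 1a), conditions (F1)--(F3) in $u|_E$ imply those for $\cell(X,Y)$ in $u$.

\smallskip
\emph{Condition (E3).} An arrow involves at most three blocks. Let $E$ consist of one letter from each. The arrow passes to $u|_E$ and $v|_E$ with its states unchanged, and the hypothesis applies. Lemma 2 is proved.

\head{DEFINITION 7} In the free monoid on six letters, identify $\sim$-equivalent limited words, and identify all words that are not limited with one another. By Lemma 1c) this is a congruence. Let $S$ be the quotient.

The class of the empty word contains no other word. The words that are not limited form a zero, and every product of $6n+1$ nonidentity elements is zero. So $S$ is a finite nilpotent monoid. Its multiplication table is computable from $n$ and $\T$.

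If $a$ is a generator, the elements $1,a,\dots,a^n,a^{n+1}=0$ are distinct. Substituting $a$ for one letter and $1$ for the others, we obtain the following fact. In an identity of $S$, each letter either occurs equally often on the two sides, or occurs more than $n$ times on both.

\head{LEMMA 3} \emph{If $u$ is limited, then $S$ satisfies $u\approx v$ if and only if $u\sim v$.}

\head{PROOF} Let $u\sim v$, and substitute words in the generators for the letters. The results are rearrangements of each other. Either neither is limited, or they are equivalent by Lemma 1c). In both cases they are equal in $S$.

Conversely, let $S$ satisfy $u\approx v$. Then $v$ is limited. For $|E|\le6$, substitute distinct generators for the letters of $E$, and $1$ for the other letters. This gives $u|_E\sim v|_E$, and Lemma 2 applies. Lemma 3 is proved.

\head{LEMMA 4} \emph{If there is a model of size $N$, then every basis of the identities of $S$ contains an identity with at least $2N$ distinct letters.}

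\head{PROOF} Regard the symbols $c_1,d_1,\dots,c_N,d_N$ of the model as letters. Denote them also by $z_1,\dots,z_r$, in this order, where $r=2N$. For $k\ge11$, let $w_k$ list them in the order $<_k$. Put $C=c_N\cdots c_1$ and $D=d_1\cdots d_N$, and let
\begin{align*}
w&=z_1^2\,(z_1z_2)^2(z_2z_3)^2\cdots(z_{r-1}z_r)^2\,z_r^2\cdot z_1^2z_2^2\cdots z_r^2\cdot w_{11}\cdots w_n,\\
u&=D\,(CD)\,C\cdot z_1\,(z_1z_2)(z_2z_3)\cdots(z_{r-1}z_r)\,z_r\cdot w,\\
v&=D\,(DC)\,C\cdot z_1\,(z_2z_1)(z_3z_2)\cdots(z_rz_{r-1})\,z_r\cdot w.
\end{align*}
In both $u$ and $v$, the first four occurrences of every letter precede $w$. The three parts of $w$ contain the occurrences numbered $5$--$8$, $9$--$10$ and $11$--$n$. Every letter is a proper block, and the links are $z_1\to z_2\to\dots\to z_r$.

The pairs of occurrences that change order are the bits $\cell(c_j,d_i)$ and all the switches. These bits are free: (F1) and (F2) follow from the forms of $C$ and $D$, and (F3) from the definition of a model. The arrows are exactly
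\begin{multline}\label{circuit}
\cell(c_1,d_1)\Rightarrow\sw(z_1,z_2)\Rightarrow\sw(z_2,z_3)\Rightarrow\cdots\\
\cdots\Rightarrow\sw(z_{r-1},z_r)\Rightarrow\cell(c_N,d_N).
\end{multline}
All bits in (\ref{circuit}) have state $0$ in $u$ and state $1$ in $v$. No arrow is violated in either word, so $u\sim v$.

In any word equivalent to $u$, the states along (\ref{circuit}) are nondecreasing. If the last state is $1$, then $d_1[2],d_N[2],c_N[1],c_1[1]$ stand in this order, so the first state is also $1$. Hence all bits in (\ref{circuit}) have the same state.

Now derive $u\approx v$ from a basis. By Lemma 3, all words in the derivation are equivalent to $u$. Some step $p\theta(s)q\mapsto p\theta(t)q$ must therefore change all the switches at once. The word $s$ is limited, so $s\sim t$. By Lemma 1c), each of the $r$ blocks $z_i$ is the image of a block of $s$. Thus $s$ has at least $r$ distinct letters. Lemma 4 is proved.

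\head{LEMMA 5} \emph{If all models have size at most $N_0$, where $N_0\ge2$, then $S$ is finitely based.}

\head{PROOF} Let $\Gamma$ consist of the identities
\begin{equation}\label{heavy}
t_0xt_1x\cdots t_nx\approx x^{n+1}t_0t_1\cdots t_n,\qquad x^{n+1}t_0x\approx x^{n+1}t_0,
\end{equation}
those obtained from them by erasing some of the $t_i$, and all identities $s\approx t$ with $s\sim t$ and $1\le|s|\le2n(2N_0+2)+1$. Up to renaming letters, $\Gamma$ is finite. It holds in $S$ by Lemma 3, and because both sides in (\ref{heavy}) are zero unless $x=1$.

Consider any identity of $S$. The same letters occur more than $n$ times on its two sides. Using (\ref{heavy}), we collect each such letter $x$ at the front as $x^{n+1}$, in the same order on both sides. What remains on the two sides is limited. It is again an identity of $S$, as one sees by substituting $1$ for the collected letters. So it suffices to derive $u\approx v$ from $\Gamma$ when $u\sim v$.

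We use induction on the number of bits with different states in $u$ and $v$. If there are none, then $u=v$. Otherwise, exchanging $u$ and $v$ if necessary, we may assume that the set
\[
R=\{\text{bits with state $0$ in $u$ and state $1$ in $v$}\}
\]
is nonempty. All bits of $R$ are free. Call a bit \emph{tight} if its two copies are adjacent in $u$. We need two facts.

\smallskip
(i) \emph{Every switch in $R$ is tight.} An occurrence between its two copies would have to change order with one of them. But each of these copies belongs to only one bit.

\smallskip
(ii) \emph{Let $\cell(X,Y)\in R$. The factor of $u$ from $X[1]$ to $Y[2]$, inclusive, consists of first and second copies of blocks. If $X'[1]$ precedes $Y'[2]$ in this factor, then $\cell(X',Y')\in R$.} Indeed, an occurrence strictly between $X[1]$ and $Y[2]$ changes order with one of them, so (E2) gives the first assertion. For the second, the orders $<_1$ and $<_2$ are the same in both words, so in $v$ the positions satisfy
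\[
Y'[2]\le Y[2]<X[1]\le X'[1].
\]
This also shows that $X'\ne Y'$.

\smallskip
We now choose a nonempty set $Q\subseteq R$ that is \emph{closed}, in the sense that every arrow from a bit of $Q$ to a bit of $R$ ends in $Q$. We also construct a word $u'$ in which exactly the bits of $Q$ have been reversed. Call a bit of $R$ \emph{ready} if it is tight and no arrow leads from it to a bit of $R$.

\smallskip
a) \emph{There is a ready bit.} Let $Q$ consist of this bit, and obtain $u'$ by exchanging its two copies.

\smallskip
b) \emph{No bit is ready.} By (i), an arrow leads from every switch in $R$ to a bit of $R$. Since links form no cycles, following these arrows brings us to a cell. So $R$ contains a cell. By (ii) it contains a tight cell, because the factor in (ii) has a first copy immediately followed by a second copy.

This tight cell is not ready, so an arrow leads from it to a switch in $R$. Follow the arrows until the next cell is reached. By Definition 4 we obtain links
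\[
C_1\to D_1\to C_2\to D_2\to\dots\to C_N\to D_N,\qquad N\ge2,
\]
whose kinds are those required in a model. The switches of all these links belong to $R$. So do $\cell(C_N,D_N)$ and the tight cell $\cell(C_1,D_1)$. Moreover $C_{i+1}<_1C_i$ and $D_i<_2D_{i+1}$. Thus the copies
\begin{equation}\label{row}
C_N[1],\dots,C_1[1],\ D_1[2],\dots,D_N[2]
\end{equation}
stand in this order in $u$. By (ii), every $\cell(C_j,D_i)$ belongs to $R$, and hence is free. Condition (F3) shows that these $2N$ blocks form a model. Therefore $N\le N_0$.

We claim that there is nothing between the copies in (\ref{row}). We already know this for $C_1[1]$ and $D_1[2]$. By (ii), every other gap consists of first and second copies.

Suppose that a first copy $X[1]$ lies between $C_{i+1}[1]$ and $C_i[1]$. Then $\cell(X,D_i)\in R$, contrary to (F1). So this gap, if nonempty, begins with a second copy $Y[2]$. Then $\cell(C_{i+1},Y)$ is tight and belongs to $R$. No arrow leaves it, because the only link leaving $C_{i+1}$ is not initial. It is therefore ready, a contradiction.

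Similarly, a second copy $Y[2]$ between $D_i[2]$ and $D_{i+1}[2]$ would give $\cell(C_{i+1},Y)\in R$, contrary to (F2). So this gap, if nonempty, ends with a first copy $X[1]$. Then $\cell(X,D_{i+1})$ is tight and belongs to $R$. It is ready, because the only link entering $D_{i+1}$ is not initial. This proves the claim.

Let $Q$ consist of the $N^2$ cells $\cell(C_j,D_i)$ and the switches of the $2N-1$ displayed links. The only arrows leaving bits of $Q$ are the ones we followed, so $Q$ is closed. Obtain $u'$ by exchanging the two halves of (\ref{row}), and exchanging the two adjacent copies of each switch in $Q$.

\smallskip
In both cases $u\sim u'$. Condition (E2) holds by construction, and (E1) by the Remark. For (E3), take an arrow $\alpha\Rightarrow\beta$. If its pair of states in $u'$ equals that in $u$ or that in $v$, there is nothing to prove. Otherwise both bits change between $u$ and $v$, and exactly one belongs to $Q$. Condition (E3) for $u,v$ forbids a change between $(1,0)$ and $(0,1)$. So the pair is $(0,0)$ in $u$ and $(1,1)$ in $v$. Since $Q$ is closed, the pair in $u'$ is $(0,1)$. The arrow is then violated in neither $u$ nor $u'$.

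It remains to derive $u\approx u'$ from $\Gamma$. Mark the blocks of the bits in $Q$, and also their neighbours. At most $2N_0+2$ blocks are marked. In $u$, replace each marked block by a single letter, the same in all its copies. Replace each maximal nonempty piece outside these copies by a new letter, used only once. The result is a limited word $s$ of length at most $2n(2N_0+2)+1$. Make in $s$ the exchanges that turned $u$ into $u'$, and call the result $t$. Then $u=\theta(s)$ and $u'=\theta(t)$ for a substitution $\theta$ of nonempty words.

The blocks of $s$ are the letters that replace marked blocks. Their copies have the same order and the same adjacencies as in $u$. Consequently the blocks of the bits in $Q$ remain proper and keep their neighbours. These bits remain free, and the arrows incident with them are the same, with the same states. Hence $s\sim t$, and $s\approx t$ belongs to $\Gamma$.

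Finally, $u'\sim v$, and these two words differ in fewer bits than $u$ and $v$ do. The induction is complete, and Lemma 5 is proved.

\medskip
Lemmas 4 and 5 prove the Proposition. We now choose $n$ and $\T$.

\head{DEFINITION 8} A \emph{counter machine} has finitely many states, including a start state and a final state, finitely many counters holding nonnegative integers, and a finite nonempty set of transitions. A transition leads from one state to another (possibly the same), tests some of the counters for zero, and adds $-1$, $0$ or $1$ to each counter. It can be applied if the tested counters are zero and no counter becomes negative. The machine may be nondeterministic.

We require that no transition enter the start state, and that every transition leaving it test all counters. An \emph{accepting run} is a nonempty sequence of successively applied transitions from the start state to the final state.

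\head{LEMMA 6} \emph{From a counter machine one can compute $n$ and $\T$ such that, for every $N\ge2$, there is a model of size $N$ if and only if the machine has an accepting run of length $N-1$.}

\head{PROOF} Choose $\ell$ and a map from $\{0,1\}^\ell$ onto the set of transitions. Let $n$ be $12+\ell$ plus the number of counters. For distinct symbols $x,y$, let $\tau(x,y)$ be the transition named by the truth values of $x<_ky$ for $13\le k\le12+\ell$. Assign one of the remaining orders to each counter.

Let $\T$ consist of the types of the sextuples $(a,x,a',b,y,b')$ with $x\notin\{a,a'\}$ and $y\notin\{b,b'\}$ that satisfy the conditions below. Conditions (M2)--(M4) are imposed for every counter, with $\prec$ denoting its order.
\begin{itemize}
\item[(M1)] If $(b,y)$ is initial, then $\tau(y,b')$ leaves the start state. If $(x,a')$ is terminal, then $\tau(a,x)$ enters the final state. If $x=b$, then $\tau(a,x)$ enters the state that $\tau(y,b')$ leaves.
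\item[(M2)] We have $a\prec a'$. If $\tau(a,x)$ leaves the start state, then also $a\prec b$ and $a\prec b'$.
\item[(M3)] If $\tau(y,b')$ tests the counter, then $b\prec a'$.
\item[(M4)] According as $\tau(y,b')$ adds $0$, $1$ or $-1$ to the counter,
\[
a'\prec b\iff a'\prec b',\qquad a\prec b\iff a'\prec b',\qquad a'\prec b\iff a\prec b'.
\]
\end{itemize}

Take a model of size $N$, and put $\tau_i=\tau(d_i,c_{i+1})$. The conditions hold for
\[
(a,x,a',b,y,b')=(d_j,c_{j+1},d_{j+1},c_i,d_i,c_{i+1}),\qquad 1\le i,j<N.
\]
By (M1), the transitions $\tau_1,\dots,\tau_{N-1}$ form a path from the start state to the final state.

Fix a counter. By (M2), $d_1\prec\dots\prec d_N$, and $d_1\prec c_i$ for all $i$. Define $m_i\in\{0,\dots,N-1\}$ by letting $m_i+1$ be the number of $j$ with $d_j\prec c_i$. Then $d_j\prec c_i$ is equivalent to $m_i\ge j-1$. Condition (M3) says that $m_i=0$ whenever $\tau_i$ tests the counter. In particular $m_1=0$. Taken over all $j$, the three cases of (M4) say, respectively, that
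\[
m_{i+1}=m_i,\qquad m_{i+1}=\min(m_i+1,N-1),\qquad m_i=\min(m_{i+1}+1,N-1).
\]
By induction $m_i\le i-1\le N-2$ for $i<N$. So in every case $m_{i+1}-m_i$ is the number added by $\tau_i$. The path is therefore an accepting run.

Conversely, take an accepting run $\tau_1,\dots,\tau_{N-1}$. Any prescribed comparisons between consecutive terms of $c_1,d_1,\dots,c_N,d_N$ are realized by a linear order: insert each new term as the greatest or the least. So we can choose $<_{11},\dots,<_{12+\ell}$ to give the required kinds and to give $\tau(d_i,c_{i+1})=\tau_i$.

For each counter, let $m_i\le i-1$ be its content after $i-1$ transitions. Put $d_1\prec\dots\prec d_N$, and place $c_i$ after exactly $m_i+1$ of these symbols. Only $\tau_1$ leaves the start state, so (M2) holds. Conditions (M1), (M3) and (M4) hold by the calculations above. Lemma 6 is proved.

\medskip
Let $W_e$ be the $e$th recursively enumerable set. The set of $e$ for which $W_e$ is finite is $\Sigma^0_2$-complete [14, Chapter IV]. From $e$ one can compute a deterministic counter program that, started with $k$ in its first counter and zero in the others, halts exactly when $k\in W_e$ [15]. Precede it by a new start state and by a loop that increases the first counter any number of times.

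The accepting runs of the resulting machine correspond bijectively to the elements of $W_e$. There are finitely many runs of each length, so their lengths are bounded if and only if $W_e$ is finite. By Lemma 6 and the Proposition, we can compute from $e$ a six-generated finite nilpotent monoid that is finitely based if and only if $W_e$ is finite. This completes the proof of the theorem.

\head{COROLLARY} \emph{a) Neither the finitely based nor the nonfinitely based finite semigroups can be listed by an algorithm.}

\emph{b) No algorithm decides whether a given finite set of identities is a basis for a given finite semigroup.}

\emph{c) There is no computable function $f$ such that every finitely based semigroup of order $m$ has a basis in $f(m)$ letters.}

\head{PROOF} A $\Sigma^0_2$-complete set is neither $\Sigma^0_1$ nor $\Pi^0_1$, which gives a). An algorithm as in b) would make the finite basis property $\Sigma^0_1$. A function as in c) would allow us to take $k=f(|S|)$ in $(*)$, making the property $\Pi^0_1$.

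\head{REMARK} The monoids studied in [12] are Rees quotients of free monoids, while $S$ also identifies distinct nonzero words. The theorem does not settle the finite basis problem for that narrower class.

\bigskip
\begin{center}CITED LITERATURE\end{center}

\begingroup
\parindent=0pt \parskip=4pt
[1] McKENZIE R. Tarski's finite basis problem is undecidable // Internat. J. Algebra Comput. 1996. V.~6. P.~49--104.

[2] VOLKOV M.\,V. The finite basis problem for finite semigroups // Sci. Math. Jpn. 2001. V.~53. P.~171--199.

[3] BEAN D., EHRENFEUCHT A., McNULTY G. Avoidable patterns in strings of symbols // Pacific J. Math. 1979. V.~85. P.~261--294.

[4] ZIMIN A.\,I. Blocking sets of terms // Mat. Sb. 1982. V.~119. P.~363--375.

[5] BAKER K.\,A., McNULTY G.\,F., TAYLOR W. Growth problems for avoidable words // Theoret. Comput. Sci. 1989. V.~69. P.~319--345.

[6] MELNICHUK I. Avoidable words // arXiv:1801.07458, 2018.

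[7] OCHEM P. The avoidability indices of formulas // arXiv:2612.26006, 2026.

[8] OCHEM P. Undecidability of binary avoidability for triples of distinct variables // arXiv:2612.33867, 2026.

[9] SAPIR M.\,V. Problems of Burnside type and the finite basis property in varieties of semigroups // Izv. Akad. Nauk SSSR Ser. Mat. 1987. V.~51. P.~319--340.

[10] SAPIR M.\,V. Inherently nonfinitely based finite semigroups // Mat. Sb. 1987. V.~133. P.~154--166.

[11] PERKINS P. Bases for equational theories of semigroups // J. Algebra. 1969. V.~11. P.~298--314.

[12] JACKSON M., SAPIR O. Finitely based, finite sets of words // Internat. J. Algebra Comput. 2000. V.~10. P.~683--708.

[13] BIRKHOFF G. On the structure of abstract algebras // Proc. Cambridge Philos. Soc. 1935. V.~31. P.~433--454.

[14] SOARE R.\,I. Recursively Enumerable Sets and Degrees. Berlin: Springer, 1987.

[15] MINSKY M. Computation: Finite and Infinite Machines. Englewood Cliffs: Prentice-Hall, 1967.
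\par
\endgroup
\end{document}
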